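\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HD}{\dim_{H}}
\newcommand{\Q}{{\sl QED.}}
\newcommand{\sect}[1]{\par\vskip20pt\noindent{\Large\bf #1}\par\nopagebreak}
\newcommand{\subs}[1]{\par\vskip10pt\noindent{\bf #1}\par\nopagebreak}
\newcommand{\head}[1]{\par\vskip5pt\noindent{\sc #1}}
\newcommand{\pf}{\par\noindent{\sl Proof.} }

\begin{document}

\centerline{\Large\bf Period Doubling and Other Toeplitz Hamiltonians}
\vskip10pt
\centerline{\Large\bf Hausdorff dimension of the spectrum and transport}
\vskip15pt
\centerline{Claude. Autonomous unpublished manuscript}

\vskip30pt
\centerline{\Large\bf Abstract}
\vskip10pt
We prove that the spectrum of the period doubling Hamiltonian has Hausdorff
dimension one, at every coupling and near each of its points, and that all of
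its time-averaged transport exponents equal one. The same holds for every
simple Toeplitz potential, and for the positively weighted two-ended Schreier
graphs of the Grigorchuk group. The trace recursion is viewed in the
Ulam--von Neumann metric. There it is a perturbation of a linear expanding
mapping, and the size of the perturbation drifts slowly. We find energies at
which this size is small, and we keep it small at an arbitrarily small cost in
dimension.

\vskip25pt
\centerline{\Large\bf Contents}
\vskip10pt
\noindent \S 1 Introduction

\noindent \S 2 The Trace Recursion

\S 2.1 Transfer matrices and periodic spectra

\S 2.2 The recursion in the singular metric

\noindent \S 3 Good Intervals

\S 3.1 The definition of good intervals and edge points

\S 3.2 Asymptotics at an edge point

\noindent \S 4 Geometry Of The Spectrum

\S 4.1 Cantor sets for the linear model

\S 4.2 The uniform distortion lemma

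\S 4.3 The proofs of Theorem C and Theorem A

\S 4.4 The proof of Theorem B

\S 4.5 Schreier graphs of the Grigorchuk group

\pagebreak

\sect{\S 1 Introduction}

The mapping $x\mapsto x^{2}-2$ of $[-2,2]$ is, up to an affine change, the
example of Ulam and von Neumann [UN]. If length is measured by the singular
metric $|dx|/\sqrt{4-x^{2}}$, that is, in the coordinate $x=2\cos\theta$, the
mapping just doubles $\theta$. Jiang [J] used this metric and a smoothed
version of it to obtain distortion estimates for perturbations of the mapping
which stay uniform as the perturbation tends to zero. For the quadratic family
he deduced that the invariant Cantor set has Hausdorff dimension
$1-O(\sqrt{\ep})$, where $\ep$ is the size of the perturbation. We apply this
idea to a spectral problem which has no small parameter.

Let ${\cal A}$ be a finite set of real numbers. For $k\geq0$, take integers
$n_{k}\geq2$ and letters $v_{k}\in{\cal A}$ with $v_{k+1}\neq v_{k}$. Let
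$p_{0}$ be the empty word and
\[ p_{k+1}=(p_{k}v_{k})^{n_{k}-1}p_{k}. \]
The word $p_{k}v_{k}$ has length $q_{k}=n_{0}\cdots n_{k-1}$. We call
$\omega\in{\cal A}^{\Z}$ a \underline{simple Toeplitz sequence} if each of its
finite subwords occurs in some $p_{k}$. By a \underline{Toeplitz Hamiltonian}
we mean one of two operators on $\ell^{2}(\Z)$: the Schr\"odinger operator
\[ (H\psi)(m)=\psi(m+1)+\psi(m-1)+\omega_{m}\psi(m), \tag{1.1} \]
or, when ${\cal A}\subset(0,\infty)$, the Laplacian
\[ (H\psi)(m)=\frac{\psi(m+1)-\psi(m)}{\omega_{m}}
-\frac{\psi(m)-\psi(m-1)}{\omega_{m-1}}. \tag{1.2} \]
We write $\Sigma$ for the spectrum of $H$.

The main example is the \underline{period doubling Hamiltonian}. It is (1.1)
with $n_{k}=2$ and with $v_{k}$ alternating between two values $a\neq b$. Its
potential is generated by the substitution $a\mapsto ab$, $b\mapsto aa$, and
$|a-b|$ is its coupling.

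The Fibonacci, Thue--Morse and period doubling Hamiltonians are the standard
substitution models of a one-dimensional quasicrystal. Their spectra are
Cantor sets of Lebesgue measure zero. In the Fibonacci case the Hausdorff
dimension tends to zero at large coupling [DEGT] and to one at small coupling
[DG]. In the Thue--Morse case Liu and Qu [LQ2] found a positive lower bound
independent of the coupling, and Liu and Lv [LL] recently proved that the
dimension is one. Theirs is the result closest to ours. In the period doubling
case zero measure is due to Bellissard, Bovier and Ghez [BBG] (see [LQ1] for
simple Toeplitz potentials), and the value of the dimension has remained open.
The best estimate we know is that of Liu, Qu and Yao [LQY],
\[ \HD\Sigma\geq\frac{\log((1+\sqrt5)/2)}{\log4}=0.347\ldots \]

\head{Theorem A.} {\em Suppose $H$ is a Toeplitz Hamiltonian and $V$ is an open
interval which meets $\Sigma$. Then $\HD(\Sigma\cap V)=1$.}

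The spreading of a wave packet is measured by the time-averaged moments
\[ {\cal M}_{\nu}(T)=\frac2T\int_{0}^{\infty}e^{-2t/T}\sum_{m\in\Z}|m|^{\nu}
|\langle\delta_{m},e^{-itH}\delta_{0}\rangle|^{2}\,dt,\qquad\nu>0. \]
The lower and upper limits of $\log{\cal M}_{\nu}(T)/(\nu\log T)$ as
$T\to\infty$ are the \underline{transport exponents}. For the period doubling
Hamiltonian and large $\nu$, Damanik and Tcheremchantsev [DT] obtained positive
lower bounds from the solutions at special energies. We find the exact values.

\head{Theorem B.} {\em For every Toeplitz Hamiltonian and every $\nu>0$,}
\[ \lim_{T\to\infty}\frac{\log{\cal M}_{\nu}(T)}{\nu\log T}=1. \]

\head{Corollary 1.} {\em At every coupling, the period doubling Hamiltonian has
spectrum of Hausdorff dimension one, and all its transport exponents equal
one.}

A second corollary, on the Grigorchuk group, is in \S4.5. Both theorems come
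from the following statement on transfer matrices, which are defined in \S2.1.

\head{Theorem C.} {\em Suppose $H$ is a Toeplitz Hamiltonian, $V$ is an open
interval which meets $\Sigma$, and $\ep>0$. There are a bounded set
$K\subset V$ and a constant $C$ such that

\noindent (1) $\HD K\geq1-\ep$, and

\noindent (2) for every $E\in K$ and $m\geq1$, the transfer matrix of any $m$
consecutive letters of $\omega$ has norm at most $Cm^{\ep}$.}

The traces $x_{k}$ of the words $p_{k}v_{k}$ obey a Chebyshev recursion with
an error term proportional to a second variable $\beta_{k}$. The size of
$\beta_{k}$ in the singular metric, $|\beta_{k}|/\sqrt{4-x_{k}^{2}}$, serves as
the small parameter. Unlike the parameter in [J], it moves with the dynamics,
and it is neither contracted nor expanded to first order. So two things have to
be added to the distortion estimate. We show that the parameter is arbitrarily
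small on some intervals of energies (Lemma 4). Then we overcome its drift by
rare, deliberate passages close to the singularities of the metric (Lemma 5).

Some further ideas are borrowed. Rescaling traces at a special energy to get a
cosine in the limit goes back to [LQ2]. Comparing a trace map with a linear
mapping is the method of [DG] and [L] for Sturmian potentials at small
coupling. The step from Theorem C to Theorem B is the argument of [DT].

\sect{\S 2 The Trace Recursion}

\subs{\S 2.1 Transfer matrices and periodic spectra}

Let $U(u)=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$. For
(1.1) and (1.2), respectively, put
\begin{align*}
\Psi(m)&=\begin{pmatrix}\psi(m)\\-\psi(m-1)\end{pmatrix}, &
P(E)&=\begin{pmatrix}E&1\\-1&0\end{pmatrix},\\
\Psi(m)&=\begin{pmatrix}\psi(m)\\(\psi(m)-\psi(m-1))/\omega_{m-1}\end{pmatrix}, &
P(E)&=\begin{pmatrix}1&0\\E&1\end{pmatrix}.
\end{align*}
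In both cases the equation $H\psi=E\psi$ at the site $m$ reads
$\Psi(m+1)=U(\omega_{m})P(E)\Psi(m)$. The \underline{transfer matrix} of a word
is the product of the matrices $U(v)P(E)$ over its letters $v$, with the first
letter on the right. It has determinant one.

Let $A_{k}=A_{k}(E)$ be the transfer matrix of $p_{k}v_{k}$, and let
$\lambda_{k}=v_{k+1}-v_{k}$. Since $p_{k+1}v_{k}=(p_{k}v_{k})^{n_{k}}$, a change
of the last letter gives
\[ A_{k+1}=U(\lambda_{k})A_{k}^{n_{k}}. \tag{2.1} \]
Let $x_{k}$ be the trace of $A_{k}$ and $\beta_{k}$ its lower left entry. For
real $E$, the inequality $|x_{k}|<2$ implies $\beta_{k}\neq0$. Define
polynomials by ${\sf T}_{n}(2\cos\theta)=2\cos n\theta$ and
${\sf S}_{n}(2\cos\theta)=\sin n\theta/\sin\theta$. The Cayley--Hamilton theorem
gives $A_{k}^{n}={\sf S}_{n}(x_{k})A_{k}-{\sf S}_{n-1}(x_{k})I$. Hence (compare
[BBG], [LQ1])
\[ \beta_{k+1}={\sf S}_{n_{k}}(x_{k})\beta_{k},\qquad
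x_{k+1}={\sf T}_{n_{k}}(x_{k})+\lambda_{k}\beta_{k+1}. \tag{2.2} \]

Let $\Lambda$ be the diameter of ${\cal A}$, and let $2c_{0}$ be the least
distance between two of its points. We will need the sums
\[ \Delta_{k}=\sum_{l\geq k}\lambda_{l}\frac{q_{k+1}}{q_{l+1}}
=\lambda_{k}+\frac{\Delta_{k+1}}{n_{k+1}}. \]
Since $2c_{0}\leq|\lambda_{k}|\leq\Lambda$, they satisfy
\[ |\Delta_{k}|\leq2\Lambda,\qquad
\max(|\Delta_{k}|,|\Delta_{k+1}|)\geq c_{0}. \tag{2.3} \]

For $j>k$, the word $p_{j}$ consists of copies of $p_{k}$ separated by single
letters $v_{l}$ with $l\geq k$. Therefore

\noindent ($*$) every subword of $\omega$ of length at most $q_{k}$ occurs in
$p_{k}v_{l}p_{k}$ for some $l\geq k$.

We use the following facts of Floquet theory (see [T, Chapter 7]). The set
$\Sigma_{k}=\{E\in\R:|x_{k}(E)|\leq2\}$ is the spectrum of the operator obtained
from $H$ by replacing $\omega$ with the periodic repetition of $p_{k}v_{k}$. It
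is a union of intervals, called bands. The function $x_{k}$ maps each band
monotonically onto $[-2,2]$, and $x_{k}'\neq0$ wherever $|x_{k}|<2$. Each band
has length at most $C/q_{k}$, with $C$ depending only on ${\cal A}$. The last
fact holds because the Floquet eigenvalues are uniformly Lipschitz in the
quasimomentum, which ranges over $[0,\pi/q_{k}]$.

\subs{\S 2.2 The recursion in the singular metric}

Suppose $E$ is real and $|x_{k}|<2$. Choose a real $\theta$ and define $w$ by
\[ x_{k}=2\cos\theta,\qquad w=\frac{2\sin\theta}{\beta_{k}}. \]
We call $(\theta,w)$ \underline{singular coordinates} of level $k$. Replacing
$\theta$ by $-\theta$ changes the sign of $w$. The small parameter of \S1 is
$1/|w|$.

Suppose $\sin\phi\neq0$ and $1-2\tau\cot\phi-\tau^{2}>0$. Put
$G(\phi,\tau)=(1-2\tau\cot\phi-\tau^{2})^{1/2}$. Since
\[ 1-(\cos\phi+\tau\sin\phi)^{2}=G(\phi,\tau)^{2}\sin^{2}\phi, \]
there is a unique $\Phi=\Phi(\phi,\tau)$ in the same component of
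$\R\setminus\pi\Z$ as $\phi$ with $\cos\Phi=\cos\phi+\tau\sin\phi$. It satisfies
$\sin\Phi=G\sin\phi$.

\head{Lemma 1.} {\em Suppose $(\theta,w)$ are singular coordinates of level $k$.
Let $\phi=n_{k}\theta$ and $\tau=\lambda_{k}/w$. If $G(\phi,\tau)$ is defined,
then
\[ \theta'=\Phi(\phi,\tau),\qquad w'=w\,G(\phi,\tau) \]
are singular coordinates of level $k+1$.}

\pf By (2.2), $\beta_{k+1}=2\sin\phi/w$ and
$x_{k+1}=2\cos\phi+2\tau\sin\phi=2\cos\theta'$. So
$2\sin\theta'/\beta_{k+1}=w\sin\theta'/\sin\phi=wG$. \Q

The functions $\Phi-\phi$ and $\log G$ are smooth, are $\pi$-periodic in $\phi$,
and vanish at $\tau=0$. So for each $\eta>0$ there is a $C$ such that, for
$\dist(\phi,\pi\Z)\geq\eta/2$ and $|\tau|\leq1/C$,
\[ \begin{gathered}
|\Phi-\phi|+|\partial_{\phi}\Phi-1|+|\partial_{\phi}\log G|\leq C|\tau|,\\
|\partial_{\tau}\Phi|+|\partial_{\tau}\log G|\leq C,\qquad
|G-1+\tau\cot\phi|\leq C\tau^{2}.
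\end{gathered} \tag{2.4} \]
These bounds do not involve $n_{k}$. The last one says that $w'$ is close to
$w-\lambda_{k}\cot\phi$ when $w$ is large.

\head{Lemma 2.} {\em In the situation of Lemma 1, suppose $w>0$. The M\"obius
transformations $A_{k}$ and $A_{k+1}$ have fixed points $\zeta$ and $\zeta'$ in
the upper half plane, and}
\[ \operatorname{Im}\zeta=w/2,\qquad 2(\zeta'-\zeta)=\lambda_{k}+i(w'-w). \]

\pf Let $d_{k}$ be the upper left entry of $A_{k}$ minus its lower right entry.
The fixed point equation gives $2\zeta=d_{k}/\beta_{k}+iw$. By (2.1),
$d_{k+1}={\sf S}_{n_{k}}(x_{k})d_{k}+\lambda_{k}\beta_{k+1}$. So
$d_{k+1}/\beta_{k+1}=d_{k}/\beta_{k}+\lambda_{k}$. \Q

\sect{\S 3 Good Intervals}

\subs{\S 3.1 The definition of good intervals and edge points}

\head{Definition 1.} {\em Let $W>0$. A compact interval $J$ of energies is
\underline{$W$-good} of level $k$ if there are smooth singular coordinates
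$(\theta,w)$ of level $k$ on $J$ such that

\noindent (a) $\theta$ is a diffeomorphism from $J$ onto $[\pi/4,3\pi/4]+j\pi$
for some integer $j$, and

\noindent (b) $w\geq W$ and $|d\log w/d\theta|\leq2$ on $J$.}

\head{Definition 2.} {\em A real number $E_{0}$ is an \underline{edge point} if,
for some $m$, we have $\Delta_{m}\neq0$ and $x_{m}(E_{0})=2\cos(\pi/n_{m})$.}

\head{Lemma 3.} {\em Every open interval which meets $\Sigma$ contains an edge
point.}

\pf Let $E\in\Sigma$. For each large $L$ there is a unit vector $\psi$,
supported on $L$ consecutive sites, with $\|(H-E)\psi\|\leq C/L$. To see this,
let $\chi_{j}$ be the integer translates of a tent function of width $L$,
normalized so that $\sum\chi_{j}^{2}=1$. Then
$\sum_{j}\|[H,\chi_{j}]f\|^{2}\leq CL^{-2}\|f\|^{2}$. If $f$ is a good enough
approximate eigenvector, a multiple of some $\chi_{j}f$ will do.

Take $L=q_{k}-2$ with $k$ large. By ($*$), the letters on and next to the
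support of $\psi$ form a subword of $p_{k}v_{l}p_{k}$ for some $l\geq k$. Since
$p_{l}$ begins and ends with $p_{k}$, this word occurs in the periodic
repetition of $p_{l}v_{l}$. So some band of $\Sigma_{l}$ lies within $C/q_{k}$
of $E$.

That band contains a point $E_{0}$ with $x_{l}(E_{0})=2\cos(\pi/n_{l})$. If
$\Delta_{l}\neq0$, it is an edge point. Otherwise $\Delta_{l+1}\neq0$ by (2.3).
By (2.2), $\beta_{l+1}(E_{0})=0$ and $x_{l+1}(E_{0})=-2$. So $E_{0}$ lies in a
band of $\Sigma_{l+1}$, and this band contains an edge point. In both cases
there is an edge point within $C/q_{k}$ of $E$. \Q

\subs{\S 3.2 Asymptotics at an edge point}

\head{Lemma 4.} {\em For every $W$, every neighborhood of an edge point contains
a $W$-good interval of some level.}

\pf Let $E_{0}$ and $m$ be as in Definition 2, and put $Y=-A_{m}^{n_{m}}$. Then
$Y(E_{0})=I$. The lower left entry of $Y$ is
$-{\sf S}_{n_{m}}(x_{m})\beta_{m}$. It has a simple zero at $E_{0}$, because the
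zeros of ${\sf S}_{n_{m}}$ are simple, $x_{m}'(E_{0})\neq0$ and
$\beta_{m}(E_{0})\neq0$. Let $b\neq0$ be its derivative at $E_{0}$.

For $l>m$ put $Q=q_{l}/q_{m+1}$ and $E=E_{0}+z/Q^{2}$, where $z$ ranges over a
fixed complex disk centered at $0$. A tilde denotes conjugation
$M\mapsto DMD^{-1}$ by $D=\operatorname{diag}(Q^{-1/2},Q^{1/2})$. We have
\[ \widetilde{U(u)}=I+\frac1Q\begin{pmatrix}0&u\\0&0\end{pmatrix},\qquad
\tilde Y=I+\frac1Q\begin{pmatrix}0&0\\bz&0\end{pmatrix}+O(Q^{-2}). \]
We claim that, uniformly in $z$ as $l\to\infty$,
\[ (-1)^{Q}\tilde A_{l}\to e^{X},\qquad
X=\begin{pmatrix}0&\Delta_{m}\\bz&0\end{pmatrix}. \tag{3.1} \]

Fix $j>m$ and put $Q'=q_{j}/q_{m+1}$. By (2.1), $(-1)^{Q'}A_{j}$ is a product of
$Q'$ factors $U(u)Y$ with $|u|\leq\Lambda$. The mean of these numbers $u$ is
\[ \sum_{i=m}^{j-1}\lambda_{i}\frac{q_{m+1}}{q_{i+1}}=\Delta_{m}+O(1/Q'). \]
Likewise, for $l>j$, the matrix $A_{l}$ is a product of $Q/Q'$ factors
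$U(u)A_{j}$ with $|u|\leq\Lambda$. After conjugation and multiplication by
$(-1)^{Q'}$, each of these factors equals
\[ I+\frac{Q'}{Q}\bigl(X+O(1/Q')\bigr)+O_{j}(Q^{-2}), \]
where only the last constant depends on $j$. So
$(-1)^{Q}\tilde A_{l}=e^{X}+O(1/Q')+O_{j}(1/Q)$. Letting first $l$ and then $j$
tend to infinity gives (3.1). By Cauchy's estimates the derivatives in $z$
converge too.

Put $z=-t^{2}/(b\Delta_{m})$ with $t\in[\pi/5,4\pi/5]$. Then $X^{2}=-t^{2}I$.
The trace and the lower left entry in (3.1) give
\[ (-1)^{Q}x_{l}\to2\cos t,\qquad
(-1)^{Q}Q\beta_{l}\to-\frac{t\sin t}{\Delta_{m}}, \]
in the $C^{1}$ norm with respect to $t$. So there are singular coordinates of
level $l$ with $\theta-\pi Q\to t$ and $w/Q\to-2\Delta_{m}/t$ in the $C^{1}$
norm. Change the sign of $\theta$ if $w<0$. For large $l$ we get a subinterval
on which (a) of Definition 1 holds, $w\geq W$, and
$|d\log w/d\theta|\leq4/\pi+o(1)\leq2$. It lies within $O(Q^{-2})$ of $E_{0}$.
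\Q

\sect{\S 4 Geometry Of The Spectrum}

In \S4.1 and \S4.2 we fix a level $k$ and count levels from it. Thus we write
$n_{l}$, $\lambda_{l}$, $\Delta_{l}$ for $n_{k+l}$, $\lambda_{k+l}$,
$\Delta_{k+l}$, and we put $Q_{l}=q_{k+l}/q_{k}\geq2^{l}$. It is essential that
the constants $\eta$, $C_{0}$ and $W$ below do not depend on $k$.

\subs{\S 4.1 Cantor sets for the linear model}

When $w=\infty$, the recursion of Lemma 1 is linear, and an initial angle $s$
becomes $Q_{l}s$. Along this orbit, (2.4) suggests that $w$ changes in $m$ steps
by
\[ F_{m}(s)=-\sum_{l=0}^{m-1}\lambda_{l}\cot(Q_{l+1}s). \]

\head{Lemma 5.} {\em For each $\gamma<1$ there are positive constants $\eta$ and
$C_{0}$, depending only on $\gamma$ and ${\cal A}$, and a set
$K_{0}\subset[\pi/3,2\pi/3]$ with $\HD K_{0}\geq\gamma$, such that every
$s\in K_{0}$ satisfies

\noindent (i) $\dist(Q_{l}s,\pi\Z)\geq\eta$ for all $l\geq0$, and

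\noindent (ii) $F_{m}(s)\geq m-C_{0}$ for all $m\geq0$.}

\pf Let $N$ be a large integer, depending only on $\gamma$ and ${\cal A}$. Put
$\eta_{1}=1/(100N)$, $\rho=N^{-3}$ and $\eta=\rho/4$. A {\em cell} of level $l$
is an interval $[j\pi/Q_{l},(j+1)\pi/Q_{l})$, and a {\em core} of level $l$ is
the closed middle third of such a cell. We start from the core $[\pi/3,2\pi/3]$
of level $0$. In each core $I$ of level $a$ already chosen, we choose cores of a
level $h$ which depends only on $a$.

{\sl Choice of base points.} By (2.3) we can fix $b\in\{a+N,a+N+1\}$ with
$|\Delta_{b}|\geq c_{0}$. Consider the grid $\pi\Z/Q_{b+1}$. The cell containing
$I$ has $Z=Q_{b+1}/Q_{a}\geq2^{N+1}$ grid points. At least $Z/3-3$ of them lie
in $I$ at distance at least $\pi/Q_{b+1}$ from its ends. Of these, at most
$Z/6+1$ belong to $\pi\Z/Q_{b}$. The others satisfy $Q_{l}g\notin\pi\Z$ for all
$l\leq b$.

Let $a<l\leq b$. As $g$ runs over the $Z$ grid points of the cell, $Q_{l}g$ runs
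evenly over a finite subgroup of $\R/\pi\Z$. So at most $4\eta_{1}Z/\pi$ of
these points have $0<\dist(Q_{l}g,\pi\Z)<2\eta_{1}$. Summing over $l$, this
removes at most $Z/30$ points. For large $N$ there remain at least $Z/10$ grid
points $g$, which we call base points, with
\[ \dist(Q_{l}g,\pi\Z)\geq2\eta_{1}\qquad(a<l\leq b). \tag{4.1} \]

{\sl Choice of cores.} For $l>b$ put $R_{l}=Q_{l}/Q_{b+1}$. Let $h$ be the first
level with $R_{h}\geq1/\rho$. Then $h\geq b+2$, and $N\leq h-a\leq2N$ for large
$N$. Put $M=\lceil\rho R_{h}/4\rceil$, and let $\sigma=\pm1$ be the sign of
$-\Delta_{b}$. For each base point $g$ and each integer $j$ with
$\lfloor M/2\rfloor\leq j<M$, we choose the core of level $h$ consisting of the
points
\[ s=g+\frac{\sigma t}{Q_{b+1}},\qquad R_{h}t\in[\pi/3,2\pi/3]+j\pi. \]
Here $\pi M/3\leq R_{h}t\leq\pi M$. We also have $R_{h-1}<1/\rho\leq R_{h}$ and
$R_{h-1}\leq R_{h}/2$. Hence
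\[ \rho/4\leq t\leq4\rho,\qquad 0<R_{l}t\leq3\pi/4\quad(b<l<h). \tag{4.2} \]
So the chosen cores are distinct and lie in $I$. Their number is at least
\[ \frac{Z}{10}\cdot\frac{\rho R_{h}}{8}=\frac{\rho}{80}\,\frac{Q_{h}}{Q_{a}}.
\tag{4.3} \]
Repeat the construction in each of them. Let $K_{0}$ be the set of points which
lie in a chosen core of every generation.

{\sl Properties (i) and (ii).} Let $s$ lie in one of the cores just chosen. For
$a<l\leq b$ we have $\dist(Q_{l}s,\pi\Z)\geq\eta_{1}$, by (4.1) and
$4\rho\leq\eta_{1}$. For $b<l\leq h$ we have $Q_{l}s\equiv\sigma R_{l}t$ modulo
$\pi$. Together with (4.2), this proves (i).

Now consider the terms $-\lambda_{l}\cot(Q_{l+1}s)$ with $a\leq l<h$. Those with
$l<b$ have total absolute value at most $(N+1)\Lambda/\eta_{1}$. The term
$l=h-1$ has absolute value at most $\Lambda$. For $b\leq l\leq h-2$ we use
$|\cot u-1/u|\leq2$ on $(0,3\pi/4]$. Up to an error of at most $4N\Lambda$,
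these terms add up to
\[ -\frac{\sigma}{t}\sum_{l=b}^{h-2}\frac{\lambda_{l}}{R_{l+1}}
=\frac{|\Delta_{b}|}{t}+\frac{\sigma\Delta_{h-1}}{R_{h}t}
\geq\frac{c_{0}}{4\rho}-2\Lambda. \]
Therefore, for large $N$,
\[ F_{h}(s)-F_{a}(s)\geq\tfrac14c_{0}N^{3}-C\Lambda N^{2}\geq2N\geq h-a, \]
where $C$ is an absolute constant. So $F_{m}(s)\geq m$ at the levels $m$ of the
successive generations. These levels are at most $2N$ apart, and by (i) each
term of $F_{m}$ has absolute value at most $\Lambda/\eta$. This proves (ii) with
$C_{0}=2N(1+\Lambda/\eta)$.

{\sl Dimension.} Let $l_{j}\geq Nj$ be the level of generation $j$. Define a
probability measure on $K_{0}$ by dividing the mass of each core equally among
the cores chosen in it. By (4.3), a core of generation $j$ has mass at most
$(80N^{3})^{j}/Q_{l_{j}}$.

An interval of length $r$, where $\pi/Q_{l_{j+1}}\leq r<\pi/Q_{l_{j}}$, meets at
most $rQ_{l_{j+1}}$ cells of level $l_{j+1}$. So its mass is at most
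$(80N^{3})^{j+1}r$. Since $r<\pi2^{-Nj}$, the mass distribution principle gives
\[ \HD K_{0}\geq1-\frac{\log_{2}(80N^{3})}{N}. \]
This is at least $\gamma$ for large $N$. \Q

\subs{\S 4.2 The uniform distortion lemma}

\head{Lemma 6} (the uniform distortion lemma). {\em Given $\eta$, $C_{0}$ and
$0<\alpha<1/10$, there is a $W$, depending only on these numbers and on
${\cal A}$, with the following property. Suppose $J$ is a $W$-good interval of
level $k$, and every point of $K_{0}\subset[\pi/3,2\pi/3]$ satisfies (i) and
(ii). Then there are a mapping $s\mapsto E(s)$ from $K_{0}$ to $J$ and a
constant $C$ such that

\noindent (a) $|s-s'|\leq C|E(s)-E(s')|^{1-3\alpha}$ for $s,s'\in K_{0}$, and

\noindent (b) at each energy $E(s)$, the matrices $A_{k+l}$, $l\geq0$, have
fixed points $\zeta_{l}$ in the upper half plane, and the hyperbolic distance
from $\zeta_{l}$ to $\zeta_{l+1}$ is at most $\alpha$.}

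\pf Let $(\theta_{0},w_{0})$ be the coordinates of Definition 1. Conditions (i)
and (ii) are $\pi$-periodic, so we translate $K_{0}$ by a multiple of $\pi$ into
$\theta_{0}(J)$. Define $(\theta_{l},w_{l})$ recursively by Lemma 1, wherever
this is possible. These functions of the energy do not depend on $s$. Put
$\kappa_{l}=d\log w_{l}/d\theta_{l}$. Fix $\delta>0$ with
\[ \delta\leq\min(\eta/4,\pi/12),\qquad
\frac{2\Lambda\delta}{\sin^{2}(\eta/2)}\leq\frac14. \]
We take $W\geq2C_{0}$ large. The constants in the symbols $O(\cdot)$ below
depend only on $\eta$ and ${\cal A}$.

For $s\in K_{0}$ we construct nested compact intervals $J_{l}=J_{l}(s)\subset J$
such that $\theta_{l}$ is a diffeomorphism from $J_{l}$ onto
$[Q_{l}s-\delta,Q_{l}s+\delta]$, and on $J_{l}$
\[ w_{l}\geq W+F_{l}(s)-l/2,\qquad|\kappa_{l}|\leq2. \tag{4.4} \]
The interval $J_{0}$ exists because $J$ is $W$-good.

Suppose $J_{l}$ is given. By (ii) and (4.4), $w_{l}\geq W/2$, so
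$\tau=\lambda_{l}/w_{l}=O(1/W)$. As $n_{l}\geq2$, there is a subinterval
$J'\subset J_{l}$ which $\phi=n_{l}\theta_{l}$ maps onto
$[Q_{l+1}s-2\delta,Q_{l+1}s+2\delta]$. By (i), the estimates (2.4) apply on
$J'$. Since $d\tau/d\theta_{l}=-\tau\kappa_{l}$, we get
\begin{align*}
\frac{d\theta_{l+1}}{d\theta_{l}}
&=n_{l}\,\partial_{\phi}\Phi-\tau\kappa_{l}\,\partial_{\tau}\Phi
=n_{l}\bigl(1+O(1/W)\bigr),\\
\frac{d\log w_{l+1}}{d\theta_{l}}
&=\kappa_{l}+n_{l}\,\partial_{\phi}\log G-\tau\kappa_{l}\,\partial_{\tau}\log G
=\kappa_{l}+n_{l}\,O(1/W).
\end{align*}
So $\kappa_{l+1}=\kappa_{l}/n_{l}+O(1/W)$, and $|\kappa_{l+1}|\leq2$ for large
$W$. Also $w_{l+1}=w_{l}-\lambda_{l}\cot\phi+O(1/W)$. By the choice of $\delta$,
for large $W$,
\[ |w_{l+1}-w_{l}+\lambda_{l}\cot(Q_{l+1}s)|\leq1/2. \tag{4.5} \]
Thus (4.4) holds on $J'$ with $l+1$ in place of $l$. Finally, for large $W$, we
have $|\theta_{l+1}-\phi|\leq\delta/2$. So $\theta_{l+1}$ maps a subinterval
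$J_{l+1}\subset J'$ diffeomorphically onto
$[Q_{l+1}s-\delta,Q_{l+1}s+\delta]$. This completes the induction.

The construction also gives, for large $W$,
\begin{gather*}
|\theta_{l}-Q_{l}s|\leq\frac{3\delta}{2n_{l}}\leq\frac{3\delta}{4}
\quad\mbox{on }J_{l+1}, \tag{4.6}\\
e^{-\alpha l}Q_{l}\leq\frac{d\theta_{l}}{d\theta_{0}}\leq e^{\alpha l}Q_{l}
\quad\mbox{on }J_{l}. \tag{4.7}
\end{gather*}
By (4.7), the intervals $J_{l}(s)$ shrink to a point, which we call $E(s)$.

At this point, Lemma 2, (4.5) and (i) give $|\zeta_{l+1}-\zeta_{l}|=O(1)$ and
$\operatorname{Im}\zeta_{l}\geq W/4$. So (b) holds for large $W$.

To prove (a), let $E=E(s)$, $E'=E(s')$ and
$r=|\theta_{0}(E)-\theta_{0}(E')|$. Then $r\leq C|E-E'|$. If
$E'\notin J_{0}(s)$, then $r\geq\delta/4$ by (4.6), and (a) is trivial. If
$E'\in J_{m}(s)$ for all $m$, then $Q_{m}|s-s'|\leq2\delta$ for all $m$, so
$s=s'$.

Otherwise, let $m$ be the last index with $E'\in J_{m}(s)$. Apply (4.6) to both
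$s$ and $s'$, and apply (4.7) on $J_{m}(s)$. This gives
\[ |s-s'|\leq e^{\alpha m}r+3\delta/Q_{m+1}. \]
By (4.6), $\theta_{m+1}(E)$ is at distance at least $\delta/4$ from the ends of
$\theta_{m+1}(J_{m+1}(s))$. Since $E'\notin J_{m+1}(s)$, (4.7) gives
$\delta/4\leq e^{\alpha(m+1)}Q_{m+1}r$. Hence
\[ |s-s'|\leq13\,e^{\alpha(m+1)}r. \]
Since $E$ and $E'$ both lie in $J_{m}(s)$, we also have
$r\leq2\delta e^{\alpha m}/Q_{m}\leq e^{-m/3}$. So
$e^{\alpha m}\leq r^{-3\alpha}$, and (a) follows. \Q

\subs{\S 4.3 The proofs of Theorem C and Theorem A}

We now return to the original numbering of the levels.

\head{Lemma 7.} {\em In the situation of Lemma 6 there is a constant $C$ such
that, at every energy $E(s)$, the transfer matrix of any subword of $\omega$ of
length $m\geq1$ has norm at most $Cm^{6\alpha}$.}

\pf Choose $B_{l}\in SL(2,\R)$ with $B_{l}(i)=\zeta_{l}$. Then
$B_{l}^{-1}A_{k+l}B_{l}$ is a rotation. The norm of $B\in SL(2,\R)$ is
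$e^{d/2}$, where $d$ is the hyperbolic distance from $i$ to $B(i)$. So Lemma
6(b) gives
\[ \|B_{l}^{-1}B_{l+1}\|\leq e^{\alpha/2},\qquad
\|B_{l}^{-1}\|\leq\|B_{0}\|e^{\alpha l/2}. \]
The norm $\|B_{0}\|$ is bounded on the compact interval $J$.

Let $L\geq1$. Every prefix of $p_{k+L}$ has the form
\[ (p_{k+L-1}v_{k+L-1})^{j_{L-1}}\cdots(p_{k}v_{k})^{j_{0}}\,p', \]
where $0\leq j_{l}<n_{k+l}$ and $p'$ is a prefix of $p_{k}$. Its transfer matrix
is a bounded matrix times $A_{k}^{j_{0}}\cdots A_{k+L-1}^{j_{L-1}}$. Write each
factor as a rotation conjugated by $B_{l}$. We see that the norm is at most
$Ce^{\alpha L}$.

The matrix of a subword of $p_{k+L}$ is a quotient of the matrices of two
prefixes, so its norm is at most $Ce^{2\alpha L}$. By ($*$), a subword of
$\omega$ of length $m\leq2^{L}\leq q_{k+L}$ consists of at most two such
subwords and one more letter. So its matrix has norm at most $Ce^{4\alpha L}$.
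Take the least $L\geq1$ with $2^{L}\geq m$, and note that $4/\log2<6$. \Q

\vskip5pt
\noindent{\sl Proof of Theorem C.} Choose $\gamma<1$ and $0<\alpha<1/10$ with
$(1-3\alpha)\gamma\geq1-\ep$ and $6\alpha\leq\ep$. Lemma 5 gives $\eta$ and
$C_{0}$, and then Lemma 6 gives $W$. None of these depends on the level. By
Lemmas 3 and 4, $V$ contains a $W$-good interval $J$ of some level $k$. Let
$K_{0}$ be the set of Lemma 5 for this level, and let
$K=\{E(s):s\in K_{0}\}$.

By Lemma 6(a), $K_{0}$ is the image of $K$ under a mapping which is H\"older
continuous with exponent $1-3\alpha$. So
$\HD K\geq(1-3\alpha)\gamma\geq1-\ep$. Assertion (2) is Lemma 7. \Q

\vskip5pt
\noindent{\sl Proof of Theorem A.} Let $K$ be as in Theorem C. For $E\in K$, all
solutions of $H\psi=E\psi$ are polynomially bounded. By Sch'nol's theorem, an
energy with a nonzero polynomially bounded solution belongs to the spectrum. So
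$K\subset\Sigma\cap V$, and $\ep$ is arbitrary. \Q

\subs{\S 4.4 The proof of Theorem B}

The operator $H$ is bounded and tridiagonal, so
$|\langle\delta_{m},e^{-itH}\delta_{0}\rangle|\leq e^{Ct-|m|}$ for $t\geq0$.
This gives ${\cal M}_{\nu}(T)\leq CT^{\nu}$ for $T\geq1$.

For the lower bound we follow [DT]. Let $f_{z}=(H-z)^{-1}\delta_{0}$. By
Plancherel's theorem,
\[ {\cal M}_{\nu}(T)=\frac1{\pi T}\int_{\R}\sum_{m}|m|^{\nu}
|f_{E+i/T}(m)|^{2}\,dE. \tag{4.8} \]
Take $K$ from Theorem C, and let $K_{T}$ be its $1/T$-neighborhood in $\R$. The
lower box dimension of $K$ is at least $1-\ep$. So $K_{T}$ has Lebesgue measure
at least $T^{-2\ep}$ for large $T$.

Put $L=\lfloor T^{1/(1+\ep)}\rfloor$. Let $z=E+i/T$ with $E\in K_{T}$, and choose
$E'\in K$ with $|z-E'|\leq2/T$. The matrix $P$ is affine in the energy. Expand
the transfer matrix at $z$ of at most $L$ consecutive letters in powers of
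$z-E'$. By Theorem C(2), its norm is at most
\[ \sum_{j=0}^{L}\binom Lj(CL^{\ep})^{j+1}(C/T)^{j}
\leq CL^{\ep}\exp(C^{2}L^{1+\ep}/T)\leq C'L^{\ep}. \]
Its inverse has the same norm.

Let $\Psi(m)$ be the vectors of \S2.1 formed from $f_{z}$. The equation
$(H-z)f_{z}=\delta_{0}$ at the site $0$ shows that $\|\Psi(0)\|$ or
$\|\Psi(1)\|$ is at least a constant $c>0$. At all other sites $f_{z}$ solves
the homogeneous equation. So $\|\Psi(m)\|\geq c'L^{-\ep}$ either for all
$-L\leq m\leq0$ or for all $1\leq m\leq L$. By (4.8),
\[ {\cal M}_{\nu}(T)\geq c''\,T^{-1-2\ep}L^{\nu+1-2\ep} \]
for large $T$. Therefore
\[ \liminf_{T\to\infty}\frac{\log{\cal M}_{\nu}(T)}{\log T}
\geq\frac{\nu+1-2\ep}{1+\ep}-1-2\ep. \]
The right side tends to $\nu$ as $\ep$ tends to zero. \Q

\subs{\S 4.5 Schreier graphs of the Grigorchuk group}

The first Grigorchuk group is generated by four involutions $a,b,c,d$ and acts
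on the boundary of the binary tree. Grigorchuk, Lenz and Nagnibeda [GLN]
describe its two-ended orbital Schreier graphs as follows. The vertex set is
$\Z$. The connections between $m$ and $m+1$ form a simple Toeplitz sequence of
symbols, with $n_{k}=2$ and letters ${\sf a,x,y,z,x,y,z},\ldots$ The symbol
${\sf a}$ stands for one edge labelled $a$. The symbols ${\sf x,y,z}$ stand for
the three double edges labelled by two of $b,c,d$, the third generator giving a
loop at both ends.

Given positive weights $t_{a},t_{b},t_{c},t_{d}$, consider the operator
\[ (M\psi)(m)=\sum_{g\in\{a,b,c,d\}}t_{g}\,\psi(gm). \]
If $t_{b},t_{c},t_{d}$ are not all equal, its spectrum is a Cantor set of
Lebesgue measure zero [GLN].

\head{Corollary 2.} {\em Suppose $t_{b},t_{c},t_{d}$ are not all equal. Then the
spectrum of $M$ has Hausdorff dimension one near each of its points, and all
transport exponents of $M$ equal one.}

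\pf The operator $M-(t_{a}+t_{b}+t_{c}+t_{d})$ has the form (1.2). Here
$v_{0}=1/t_{a}$, and the later $v_{k}$ run periodically through the reciprocals
of $t_{b}+t_{c}$, $t_{b}+t_{d}$ and $t_{c}+t_{d}$ in some order. This sequence
is not eventually constant.

If $v_{k}=v_{k+1}$, then $p_{k+2}=(p_{k}v_{k})^{n_{k}n_{k+1}-1}p_{k}$, so the two
levels can be merged into one. After all such mergers, consecutive letters
differ and we have a Toeplitz Hamiltonian. Theorems A and B apply to it. \Q

\sect{References}
{\small
\begin{description}
\item[{[BBG]}] J. Bellissard, A. Bovier and J.-M. Ghez, Spectral properties of a
tight binding Hamiltonian with period doubling potential, Comm. Math. Phys. 135
(1991).
\item[{[DEGT]}] D. Damanik, M. Embree, A. Gorodetski and S. Tcheremchantsev, The
fractal dimension of the spectrum of the Fibonacci Hamiltonian, Comm. Math.
Phys. 280 (2008).
\item[{[DG]}] D. Damanik and A. Gorodetski, Spectral and quantum dynamical
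properties of the weakly coupled Fibonacci Hamiltonian, Comm. Math. Phys. 305
(2011).
\item[{[DT]}] D. Damanik and S. Tcheremchantsev, Power-law bounds on transfer
matrices and quantum dynamics in one dimension, Comm. Math. Phys. 236 (2003).
\item[{[GLN]}] R. Grigorchuk, D. Lenz and T. Nagnibeda, Spectra of Schreier
graphs of Grigorchuk's group and Schroedinger operators with aperiodic order,
Math. Ann. 370 (2018).
\item[{[J]}] Y. Jiang, Dynamics of certain smooth one-dimensional mappings IV.
Asymptotic geometry of Cantor sets, arXiv:math/9201288.
\item[{[L]}] A. Luna, On the spectrum of Sturmian Hamiltonians of bounded type
in a small coupling regime, arXiv:2408.01637.
\item[{[LL]}] Q. Liu and Y. Lv, The Hausdorff dimension of the spectrum of the
Thue--Morse Hamiltonian, arXiv:2609.12782.
\item[{[LQ1]}] Q. Liu and Y. Qu, Uniform convergence of Schr\"odinger cocycles
over simple Toeplitz subshift, Ann. Henri Poincar\'e 12 (2011).
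\item[{[LQ2]}] Q. Liu and Y. Qu, On the Hausdorff dimension of the spectrum of
the Thue--Morse Hamiltonian, Comm. Math. Phys. 338 (2015).
\item[{[LQY]}] Q. Liu, Y. Qu and X. Yao, The spectrum of period-doubling
Hamiltonian, Comm. Math. Phys. 394 (2022).
\item[{[T]}] G. Teschl, Jacobi Operators and Completely Integrable Nonlinear
Lattices, Amer. Math. Soc., 2000.
\item[{[UN]}] S. Ulam and J. von Neumann, On combination of stochastic and
deterministic processes, Bull. Amer. Math. Soc. 53 (1947).
\end{description}}

\end{document}
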